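\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{introresult}[2]{\par\medskip\noindent\textbf{#1 (#2).}\ \itshape}{\par\medskip}

\title{\textbf{Covering Numbers and Commutators in Finite Factors}\\[0.4em]
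\large Unitary Groups and the Fuglede--Kadison Determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be any $\II$ factor, and let $\ell(u)$ be the trace-norm distance from a unitary $u$ to the unimodular scalars. We prove that the conjugacy classes of $u_1,\dots,u_k$ multiply to the whole unitary group whenever
\[
\ell(u_1)+\dots+\ell(u_k)\ge 500,
\]
whereas they cannot do so if the sum is less than $1$. The covering number of $u$ therefore has order $1/\ell(u)$, which removes the logarithmic factor from the bound of Dowerk and Thom. It follows that every unitary in $M$ is a single commutator, a product of four symmetries, and a product of two values of any nontrivial word, and that the projective unitary group is the square of one class. We also prove that every invertible element of Fuglede--Kadison determinant one is a single commutator.
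\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the number of factors needed to express an element of a finite von Neumann factor by conjugates, symmetries or commutators. Such a factor $M$ is a matrix algebra or has type $\II$. Write $\tau$ for its normalised trace, $\U(M)$ for its unitary group, $\PU(M)=\U(M)/\T$ for the quotient by the scalars, and $C(u)$ for the conjugacy class of $u$ in $\U(M)$.

The existence questions for $\II$ factors were answered long ago. The group $\U(M)$ is perfect \cite{Broise}, the group $\PU(M)$ is simple \cite{Harpe}, and the commutator subgroup of the invertible group $\GL(M)$ is the kernel of the Fuglede--Kadison determinant \cite{FackHarpe}. Our subject is the corresponding lengths.

The strategy has parallels with Cooke's determination of covering numbers in $\GL_n(F)$ \cite{Cooke}. There, the rank of the deviation from a scalar is a budget to which each factor contributes. The budget is spent on reaching a cyclic class, two cyclic classes supply the nonscalar targets, and the scalars are handled separately. We measure the \emph{deviation} of a unitary in trace norm:
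\[
\ell(u)=\min_{\lambda\in\T}\tau(|u-\lambda|).
\]

\subsection{Covering numbers}

Our first theorem says that, up to an absolute constant, the budget is the only obstruction to covering.

\begin{introresult}{Theorem~\ref{thm-cover}}{Covering by prescribed classes}
Let $M$ be a $\II$ factor and $u_1,\dots,u_k\in\U(M)$. If $\sum_i\ell(u_i)\ge500$, then $C(u_1)\cdots C(u_k)=\U(M)$.
\end{introresult}

In particular, for nonscalar $u$ the least $k$ with $C(u)^k=\U(M)$ lies between $1/\ell(u)$ and $\lceil500/\ell(u)\rceil$. The lower bound persists if we allow inverses and shorter words and work in $\PU(M)$. For $\U(n)$ the same theorem holds with the constant $30$, independently of $n$, and with a determinant fibre as target (Theorem~\ref{thm-matrix}).

The difficulty in type $\II$ is that spectral data determine a class only up to norm closure. Matrix arguments therefore give approximate factorisations. We use them just to reach a class near an element of order three. An element of such a class moves some projection exactly off itself, and this lets two factors take any prescribed value on a corner. We then pass the uncontrolled remainder along a sequence of corners whose traces tend to zero.

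\subsection{Two cyclic classes}

Call a unitary $a$ \emph{$k$-cyclic} if there is a projection $p$ such that the projections $a^ipa^{-i}$, for $0\le i<k$, sum to $1$. These elements take the place of cyclic matrices.

\begin{introresult}{Theorem~\ref{thm-cyclic}}{Two cyclic classes}
Let $a,b$ be $k$-cyclic unitaries in a $\II$ factor. Then $C(a)C(b)$ contains every unitary $u$ with $\ell(u)>500/k$.
\end{introresult}

This reaches each nonscalar once $k$ is large. The scalars come from representations of amenable groups, and together the two constructions settle several length problems. A \emph{symmetry} is a self-adjoint unitary.

\begin{introresult}{Corollary~\ref{cor-lengths}}{Lengths in the unitary group}
Let $M$ be a $\II$ factor and $G=\U(M)$.
\begin{enumerate}[label=(\roman*)]
\item Every element of $G$ is a commutator in $G$.
\item Every element of $G$ is a product of four symmetries, and three do not always suffice.
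\item For any nontrivial words $w_1,w_2$ in a free group, $w_1(G)w_2(G)=G$.
\item There is a class $C$ whose square contains $1$ and every nonscalar, and whose cube is $G$. If $M$ has separable predual, no class has square $G$.
\end{enumerate}
\end{introresult}

Parts (i) and (iv) are the analogues of Ore's conjecture for $\U(M)$ and Thompson's conjecture for $\PU(M)$. In (iv) the scalars cost one extra factor, as they do for transvections in \cite{Cooke}.

\subsection{The kernel of the determinant}

On $\GL(M)$ there is one obstruction to being a commutator, the Fuglede--Kadison determinant $\Det x=\exp\tau(\log|x|)$. We show that there is no other.

\begin{introresult}{Theorem~\ref{thm-gl}}{Invertible commutators}
An invertible element $x$ of a $\II$ factor $M$ is a commutator in $\GL(M)$ if and only if $\Det x=1$.
\end{introresult}

Cyclicity is again the intermediate step. For a cyclic block matrix, a telescoping identity lets us distribute a product of commutators among the pivots of a triangular decomposition. Such pivots can then be merged into one commutator.

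\subsection{Related work and contributions}

For each result we record the strongest earlier statement known to us and the methods we borrow.

\begin{itemize}
\item \textbf{Covering numbers (Theorems~\ref{thm-matrix} and~\ref{thm-cover}).} Liebeck and Shalev \cite{LiebeckShalev} found the order of the covering number of every class in a finite simple group. For separable $\II$ factors, Dowerk and Thom \cite{DowerkThom} covered $\PU(M)$ by $O(|\log\ell(u)|/\ell(u))$ conjugates of $u^{\pm1}$ as $\ell(u)\to0$, leaving a logarithmic gap to the lower bound. We close that gap. Our theorem also needs no inverses, allows different classes, and covers $\U(M)$ itself. Layers of copies of $\SU(2)$ are used by Nikolov and Segal \cite{NikolovSegal} and in \cite{DowerkThom}. Passing a remainder through shrinking corners goes back to \cite{Broise,FackHarpe}. Lemma~\ref{lem-wander} is an exact compression result of the kind studied in \cite{Bourin,WenFangYao}.

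\item \textbf{Unitary lengths (Theorem~\ref{thm-cyclic} and Corollary~\ref{cor-lengths}).} Four symmetries suffice on an infinite-dimensional Hilbert space \cite{HalmosKakutani} and in properly infinite algebras \cite{Fillmore}. In type $\II$, Bhat, Nayak and Shankar \cite{BNS} obtained six in general and four for unitaries with finite spectrum. We obtain four for every unitary in a factor. Theorem~\ref{thm-cyclic} is modelled on Lev's theorem on cyclic classes \cite{Lev}, and its proof, which involves a product resembling the rotation word of \cite{Cooke}, on Got\^o's argument for compact groups \cite{Goto}. The use of $\SU(2)$ to produce word values is due to Hui, Larsen and Shalev \cite{HLS}.

\item \textbf{Invertible commutators (Theorem~\ref{thm-gl}).} Fack and de la Harpe \cite{FackHarpe} wrote elements of determinant one as finite products of commutators. Wen, Fang and Yao \cite{WenFangYao} proved the additive statement that trace-zero elements are single commutators. Our theorem is its multiplicative counterpart. The elimination argument adapts Sourour's \cite{Sourour}, and spreading commutators along a diagonal is a device of Dennis and Vaserstein \cite{DennisVaserstein}.
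\end{itemize}

The constants $30$ and $500$ have not been optimised. We do not decide whether one word value always suffices in Corollary~\ref{cor-lengths}(iii).

\subsection{Organisation of the paper}

\begin{itemize}
\item \textbf{Section~\ref{sec-deviation}} lists the standard facts we use and proves the lower bound.
\item \textbf{Section~\ref{sec-matrix}} treats determinant fibres of $\U(n)$.
\item \textbf{Section~\ref{sec-cover}} proves the covering theorem for $\II$ factors.
\item \textbf{Section~\ref{sec-cyclic}} derives the results on cyclic classes and unitary lengths.
\item \textbf{Section~\ref{sec-gl}} treats invertible elements.
\end{itemize}

\section{Deviation and products}\label{sec-deviation}

\subsection{Partitions and corners}

Unless stated otherwise, $M$ is a $\II$ factor, with no separability assumption. A \emph{partition} is a finite or countable family of nonzero orthogonal projections with sum $1$. Each corner $pMp$ is a $\II$ factor, and $\ell$ and $\Det$ in a corner are computed with its normalised trace. We use the following standard facts.

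\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Projections of equal trace are equivalent, and partial isometries extend to unitaries. Hence partitions with termwise equal traces are unitarily conjugate, as are normal elements with the same finitely supported spectral distribution. A partition into $k$ projections of trace $1/k$ identifies $M$ with $M_k(N)$ for a $\II$ factor $N$.
\item\label{F2} A normal element lies in a maximal abelian subalgebra, which is diffuse. Any projection of that subalgebra can be cut, within it, in any prescribed proportions.
\item\label{F3} An injective tracial von Neumann algebra with separable predual has a unital trace-preserving embedding into the hyperfinite $\II$ factor \cite{Connes}, and so into $M$. This applies to the algebra generated by the GNS representation of a trace on a countable amenable group. It also applies to the crossed product of a standard probability space by a measure-preserving action of such a group.
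\item\label{F4} The map $\Det\colon\GL(M)\to\mathbb{R}_{>0}$ is a homomorphism \cite{FugledeKadison}.
\end{enumerate}

We also use freely that conjugation-invariant subsets of a group commute as sets. In particular, if some of the classes in a product already cover the group, so does the whole product.

\subsection{The budget inequality}

The function $\ell$ is unchanged by conjugation, inversion and multiplication by $\T$. It vanishes exactly on the scalars and is $1$-Lipschitz for the operator norm. Since the average of $|z-\lambda|$ over $\lambda\in\T$ is $4/\pi$ for each $z\in\T$, we always have $\ell(u)\le4/\pi$. A telescope like that of \cite{Cooke} gives the lower bound.

\begin{lemma}[Budget inequality]\label{lem-budget}
In any finite factor, $\ell(u_1\cdots u_k)\le\sum_i\ell(u_i)$. Moreover, $\ell(u)\ge1$ whenever $\tau(u)=0$.
\end{lemma}

\begin{proof}
The first claim follows from $uv-\lambda\mu=(u-\lambda)v+\lambda(v-\mu)$ and unitary invariance of the trace norm. If $\tau(u)=0$, then $2=\tau(|u-\lambda|^2)\le2\tau(|u-\lambda|)$ for all $\lambda\in\T$.
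\end{proof}

Trace-zero unitaries exist in every $\II$ factor and in every determinant fibre of $\U(n)$ for $n\ge2$. Covering any of these sets therefore requires total deviation at least $1$.

\section{Determinant fibres of $\U(n)$}\label{sec-matrix}

We begin with matrices, where small deviations can be accumulated in pairs of coordinates. For $0\le\alpha\le\pi$, let $K(\alpha)$ be the class in $\SU(2)$ with eigenvalues $e^{\pm i\alpha}$.

\begin{lemma}[Covering $\SU(2)$]\label{lem-su2}
If $\alpha_1,\dots,\alpha_k\in[0,\pi/2]$ have sum at least $7\pi/4$, then $K(\alpha_1)\cdots K(\alpha_k)=\SU(2)$.
\end{lemma}

\begin{proof}
For $\alpha,\beta\le\pi/2$, the set $K(\alpha)K(\beta)$ is connected and conjugation-invariant, and it contains $K(|\alpha-\beta|)$ and $K(\alpha+\beta)$. It therefore contains all the classes in between.

Put each $\alpha_i\ge\pi/4$ in a group by itself. Collect the others greedily into groups with sum in $[\pi/4,\pi/2)$, leaving a remainder less than $\pi/4$. There are at least four groups, since otherwise the total would be less than $7\pi/4$. Each group produces a class $K(\beta)$ with $\pi/4\le\beta\le\pi/2$. Two such classes produce $K(\pi/2)$, and $K(\pi/2)^2=\SU(2)$.
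\end{proof}

A single $u_i$ may have its deviation spread over many scales. We use all of them at once, by sending its largest angles to the pairs of coordinates that have so far received least.

\begin{lemma}[One layer]\label{lem-layer}
Let $n\ge2$ and $m=\lfloor n/2\rfloor$. Fix $m$ disjoint pairs of coordinates, and let $H\cong\SU(2)^m$ be the corresponding subgroup of $\U(n)$. If $\sum_i\ell(u_i)\ge9\pi/2$, then $C(u_1)\cdots C(u_k)\supseteq dH$ for some diagonal unitary $d$.
\end{lemma}

\begin{proof}
Let $u_i$ have eigenvalues $z_1,\dots,z_n$. The mean angular distance between two of them with different indices is at least $n^{-2}\sum_{a,b}|z_a-z_b|\ge\ell(u_i)$. By averaging, there are $m$ disjoint pairs of eigenvalues whose angular distances $\theta\in[0,\pi]$ have mean at least $\ell(u_i)$.

For $i=1,\dots,k$ in turn, assign these pairs bijectively to the $m$ pairs of coordinates. The \emph{load} of a pair of coordinates is the sum of the angles assigned to it. At each step we match increasing loads with decreasing angles. Any two loads then always differ by at most $\pi$, because their new difference is the difference of two numbers in $[0,\pi]$. The final mean load is at least $9\pi/2$, so every load is at least $7\pi/2$.

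A pair of eigenvalues at distance $\theta$ is a scalar multiple of an element of $K(\theta/2)$. Conjugating by $H$ and applying Lemma~\ref{lem-su2} in each pair of coordinates gives $dH$, where $d$ collects the scalars and any unpaired coordinate.
\end{proof}

Two overlapping layers suffice to produce every diagonal matrix of the permitted determinant.

\begin{theorem}[Determinant-fibre covering]\label{thm-matrix}
Let $n\ge2$ and $u_1,\dots,u_k\in\U(n)$. If $\sum_i\ell(u_i)\ge30$, then
\[
C(u_1)\cdots C(u_k)=\{t\in\U(n):\det t=\det u_1\cdots\det u_k\}.
\]
\end{theorem}

\begin{proof}
Since $30>9\pi+4/\pi$, the list splits into two parts, each of total deviation at least $9\pi/2$. Apply Lemma~\ref{lem-layer} to the first part with the pairs $(1,2),(3,4),\dots$, and to the second with $(2,3),(4,5),\dots$, adding $(n,1)$ when $n$ is even. This gives $d_1H_1$ and $d_2H_2$.

We may take the target $t$ to be diagonal. Then $(d_1d_2)^{-1}t=\diag(t_1,\dots,t_n)$ has determinant one. It is the product, over $j<n$, of the matrices $\diag(c_j,c_j^{-1})$ in coordinates $(j,j+1)$, where $c_j=t_1\cdots t_j$. Those with $j$ odd lie in $H_1$ and the rest lie in $H_2$. All these matrices are diagonal, so $t\in d_1H_1d_2H_2$. The reverse inclusion is clear.
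\end{proof}

\section{Class products and upper bounds}\label{sec-cover}

We now work in a $\II$ factor $M$. The first stage reaches a class of a convenient approximate shape. The second obtains exact factorisations from sixteen such classes.

\subsection{Reaching a balanced class}

\begin{definition}[Balanced unitaries]
Put $\omega=e^{2\pi i/3}$. A unitary is \emph{balanced} if, for each $j\in\{0,1,2\}$, its spectral projection for $\{z:|z-\omega^j|\le1/10\}$ has trace $1/3$.
\end{definition}

By \ref{F2}, these three projections can be cut in the same prescribed proportions. Together with \ref{F1}, this gives the following property:
\begin{equation}\label{eq-cut}
\parbox{0.82\linewidth}{For any partition $(f_j)$, a balanced unitary has a conjugate that commutes with every $f_j$ and is balanced in every corner $f_jMf_j$.}
\end{equation}

\begin{proposition}[First stage]\label{prop-balanced}
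If $\sum_i\ell(u_i)>30$, then $C(u_1)\cdots C(u_k)$ contains a balanced unitary.
\end{proposition}

\begin{proof}
Choose unitaries $v_i$ with finite spectrum and $\|u_i-v_i\|\le\varepsilon$, where $k\varepsilon\le1/20$ and $\sum_i\ell(v_i)>30$. Suppose each has at most $q$ eigenvalues. Let $F_i\colon[0,1)\to\T$ be a step function with the distribution of $v_i$, taking each value on a single interval.

For a large multiple $n$ of $3$ and for $0\le t<1/n$, put
\[
d_i(t)=\diag\bigl(F_i(t),F_i(t+\tfrac1n),\dots,F_i(t+\tfrac{n-1}{n})\bigr)\in\U(n).
\]
The frequency of each eigenvalue in $d_i(t)$ is within $1/n$ of its weight in $v_i$, so $\ell(d_i(t))\ge\ell(v_i)-2q/n$. Fix $n$ so large that $\sum_i\ell(d_i(t))\ge30$ for all $t$ and $\pi/n\le1/20$.

Divide $[0,1/n)$ into finitely many intervals $I_b$ on which every $d_i$ is constant, with value $d_{i,b}$. Take a partition $(z_b)$ with $\tau(z_b)=n|I_b|$, and a unital copy of $M_n(\mathbb{C})$ in each $z_bMz_b$. By \ref{F1}, $v_i$ is conjugate to $\bigoplus_bd_{i,b}$.

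Let $h\in\U(n)$ have eigenvalues $1,\omega,\omega^2$, each with multiplicity $n/3$. Choose $\lambda_b$ with $\lambda_b^n=\prod_i\det d_{i,b}$ and $|\lambda_b-1|\le\pi/n$. Theorem~\ref{thm-matrix} writes $\bigoplus_b\lambda_bh$ as a product of conjugates of the $v_i$. The same conjugators applied to the $u_i$ give a product $g$ within $1/10$ of $g'=\bigoplus_bh$.

The spectrum of $g$ lies within $1/10$ of $\{1,\omega,\omega^2\}$. Let $e_j$ be its spectral projection near $\omega^j$, and let $e_j'$ be that of $g'$ at $\omega^j$. If $\tau(e_j)>1/3$, there is a unit vector $\xi$ in the range of $e_j\wedge(1-e_j')$, and then $\sqrt3=\|(g'-\omega^j)\xi\|\le1/5$. This is impossible. The three traces sum to $1$, so each equals $1/3$.
\end{proof}

\subsection{Prescribing a corner}

The matrix $\diag(1,\omega,\omega^2)$ sends the vector $(1,1,1)$ to an orthogonal one. The next lemma shows that this survives a perturbation, even when the errors do not commute.

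\begin{lemma}[An exactly displaced projection]\label{lem-wander}
If $g$ is balanced, there is a projection $r$ of trace $1/3$ with $rgr=0$.
\end{lemma}

\begin{proof}
Write $M=M_3(N)$ with $g=\diag(g_0,g_1,g_2)$, where $g_j=\omega^j+c_j$ and $\|c_j\|\le1/10$. For $a\in N$ with $\|a\|\le3/4$, set
\[
h_j=\tfrac13(\omega^{-j}a+\omega^ja^*),\qquad x_j=(1+h_j)^{1/2}.
\]
The $h_j$ are self-adjoint of norm at most $1/2$, with $\sum_jh_j=0$ and $\sum_j\omega^jh_j=a$. Hence
\[
\sum_jx_j^2=3,\qquad\sum_jx_jg_jx_j=a+\sum_jx_jc_jx_j.
\]
Consider $\Phi(a)=-\sum_jx_jc_jx_j$. Since $\|x_j\|^2\le3/2$, we have $\|\Phi(a)\|\le9/20$. The binomial series shows that $h\mapsto(1+h)^{1/2}$ has Lipschitz constant at most $1/\sqrt2$ on $\|h\|\le1/2$. So $\Phi$ has Lipschitz constant at most
\[
3\cdot2\sqrt{3/2}\cdot\tfrac1{10}\cdot\tfrac1{\sqrt2}\cdot\tfrac23<1.
\]
At its fixed point, the column $\xi=(x_0,x_1,x_2)^{\mathsf T}/\sqrt3$ satisfies $\xi^*\xi=1$ and $\xi^*g\xi=0$. Take $r=\xi\xi^*$.
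\end{proof}

One balanced factor can now carry a corner to an orthogonal one, and a second can bring it back in any way we choose.

\begin{lemma}[Two classes prescribe one third]\label{lem-third}
Let $g,g'$ be balanced, let $p$ be a projection of trace $1/3$, and let $v\in\U(pMp)$. Then $C(g)C(g')$ contains $v\oplus y$ for some unitary $y$ in the complementary corner.
\end{lemma}

\begin{proof}
Let $w$ be a partial isometry with $w^*w=p$ and $ww^*=q\perp p$. We claim that any balanced $g$ has a conjugate $\tilde g$ with $\tilde gp=w$. Take $r$ from Lemma~\ref{lem-wander} and a partial isometry $a$ with $a^*a=p$ and $aa^*=r$. As $a^*ga=0$, the element $a+gaw^*$ is a partial isometry with initial projection $p+q$. Extend it to a unitary $b$. Then $bp=a$ and $bw=ga$, so $b^*gbp=w$.

Apply the claim to $g'$ and $w$, and then to $g$ and the partial isometry $vw^*$ from $q$ to $p$. The resulting conjugates satisfy $\tilde g\tilde g'p=vw^*w=v$. A unitary with this property commutes with $p$.
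\end{proof}

For the remainder to shrink, we must prescribe more than half of the space.

\begin{lemma}[Eight classes prescribe two thirds]\label{lem-two-thirds}
Let $g_1,\dots,g_8$ be balanced, let $p$ be a projection of trace $2/3$, and let $v\in\U(pMp)$. Then $C(g_1)\cdots C(g_8)$ contains an element $v\oplus y$.
\end{lemma}

\begin{proof}
Cut $p$ into four projections $p_1,\dots,p_4$ of trace $1/6$ commuting with $v$. Put $f_a=p_a+(1-p)$, so that $\tau(p_a)=\tau(f_a)/3$. By \eqref{eq-cut}, we may assume that $g_{2a-1}$ and $g_{2a}$ commute with $f_a$ and with each $p_b$ for $b\ne a$, and are balanced on $f_a$.

Apply Lemma~\ref{lem-third} inside $f_aMf_a$. The product of this pair becomes an arbitrary unitary $y_a$ on $p_a$ and some unitary on $1-p$. Its components on the other $p_b$ are unchanged. On $p_a$, the product of all four pairs is therefore $y_a$ multiplied on each side by a fixed unitary. Choose $y_a$ to make it $vp_a$.
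\end{proof}

\subsection{Covering the group}

We use two sets of eight classes, each of which corrects the remainder left by the other.

\begin{proposition}[Second stage]\label{prop-sixteen}
Any sixteen balanced classes have product $\U(M)$.
\end{proposition}

\begin{proof}
Fix a target $t$. By \ref{F2}, choose a partition $(r_j)_{j\ge1}$ commuting with $t$, with $\tau(r_j)=2^{-j}$, and put $t_j=tr_j$. Use \eqref{eq-cut} to choose representatives of the first eight classes that commute with, and are balanced on, the projections
\[
r_1+r_2,\quad r_3+r_4,\quad\dots
\]
Do the same for the last eight with $r_1,\ r_2+r_3,\ r_4+r_5,\ \dots$

We conjugate within these corners so that the two products become $A=\bigoplus_jA_j$ and $B=\bigoplus_jB_j$, with $A_j,B_j\in\U(r_jMr_j)$ and $A_jB_j=t_j$. Let $B_1$ be the product of the last eight representatives on $r_1$. Note that $r_j$ has two thirds of the trace of $r_j+r_{j+1}$.

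If $j$ is odd and $B_j$ is known, Lemma~\ref{lem-two-thirds} in that corner lets us prescribe $A_j=t_jB_j^{-1}$, and it produces some $A_{j+1}$. If $j$ is even and $A_j$ is known, it lets us prescribe $B_j=A_j^{-1}t_j$, and it produces some $B_{j+1}$.

For each of the sixteen classes, the conjugators chosen in this recursion are unitaries in orthogonal corners. Their direct sum is a unitary of $M$. Since $\sum_jr_j=1$, we obtain $AB=t$.
\end{proof}

\begin{theorem}[Covering by prescribed classes]\label{thm-cover}
Let $M$ be a $\II$ factor and $u_1,\dots,u_k\in\U(M)$. If $\sum_i\ell(u_i)\ge500$, then $C(u_1)\cdots C(u_k)=\U(M)$.
\end{theorem}

\begin{proof}
A shortest initial segment of total deviation greater than $30$ has total at most $30+4/\pi$. Since $15(30+4/\pi)+30<500$, the list splits into sixteen segments, each of total greater than $30$. Apply Proposition~\ref{prop-balanced} to each segment, and then Proposition~\ref{prop-sixteen}.
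\end{proof}

\section{Cyclic classes and scalars}\label{sec-cyclic}

\subsection{Nonscalar targets}

If $s$ is a cyclic shift of order $k$, the rotation identity of \cite{Cooke} reads
\[
(us)^k=u\,(sus^{-1})\cdots(s^{k-1}us^{-(k-1)}).
\]
For block-diagonal $u$, each block on the right is a product of all $k$ blocks of $u$. We may conjugate those blocks independently, so Theorem~\ref{thm-cover} controls this product.

\begin{theorem}[Two cyclic classes]\label{thm-cyclic}
Let $a,b$ be $k$-cyclic unitaries in a $\II$ factor $M$. Then $C(a)C(b)$ contains every unitary $u$ with $\ell(u)>500/k$.
\end{theorem}

\begin{proof}
Choose a unitary function $v$ of $u$ with finite spectrum, such that $\|u-v\|\le\varepsilon$ and $\ell(u)-2\varepsilon\ge500/k$. By \ref{F2}, cut each spectral projection of $v$ into $k$ equal parts commuting with $u$. This identifies $M$ with $M_k(N)$ so that $u=\diag(u_1,\dots,u_k)$ and each block of $v$ has the distribution of $v$. Hence $\ell(u_i)\ge\ell(u)-2\varepsilon$, and $\sum_i\ell(u_i)\ge500$.

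Let $e_1,\dots,e_k$ be the standard basis of the right module $N^k$. A \emph{weighted shift} sends $e_i$ to $e_{i+1}x_i$, with indices modulo $k$ and $x_i\in\U(N)$. Write $s(z)$ for the shift with weights $1,\dots,1,z$. Conjugation by a diagonal unitary turns any weighted shift into $s(x_k\cdots x_1)$, and conjugate values of $z$ give conjugate shifts $s(z)$. By \ref{F1}, every $k$-cyclic unitary is conjugate to a weighted shift. So $a$ and $b^{-1}$ are conjugate to some $s(z)$ and $s(y)$.

By Theorem~\ref{thm-cover} in $N$, there are conjugates $u_i'$ of $u_i$ with $u_k'\cdots u_1'=y^{-1}z$. The unitary $u'=\diag(u_1',\dots,u_k')$ is conjugate to $u$. The product $u's(y)$ is a weighted shift, and its weights multiply to $u_1'yu_k'\cdots u_2'$, which is conjugate to $z$. Thus $u's(y)\in C(a)$, and so $u\in C(a)C(b)$.
\end{proof}

\subsection{Scalar targets}

A scalar has no deviation to spend. We obtain its factorisations from identities for a central element of an abstract group.

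\begin{lemma}[Realising a central element]\label{lem-central}
Let $\Gamma$ be a countable amenable group, and let $z\in\Gamma$ be central of infinite order. For every $\lambda\in\T$ there is a homomorphism $\Gamma\to\U(M)$ sending $z$ to $\lambda$.
\end{lemma}

\begin{proof}
The function equal to $\lambda^j$ at $z^j$ and to $0$ outside $\langle z\rangle$ is positive definite and conjugation-invariant. In its GNS representation $z$ acts as $\lambda$. Apply \ref{F3}.
\end{proof}

\subsection{Commutators, symmetries and words}

\begin{corollary}[Lengths in the unitary group]\label{cor-lengths}
Let $M$ be a $\II$ factor and $G=\U(M)$.
\begin{enumerate}[label=(\roman*)]
\item Every element of $G$ is a commutator in $G$.
\item Every element of $G$ is a product of four symmetries, and three do not always suffice.
\item For any nontrivial words $w_1,w_2$ in a free group, $w_1(G)w_2(G)=G$.
\item There is a class $C$ whose square contains $1$ and every nonscalar, and whose cube is $G$. If $M$ has separable predual, no class has square $G$.
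\end{enumerate}
\end{corollary}

\begin{proof}
We first show that every scalar is a value of every nontrivial word $w$. Let $F$ be the free group on its letters. By Magnus's theorem, $w$ lies in $\gamma_c(F)\setminus\gamma_{c+1}(F)$ for some term $\gamma_c(F)$ of the lower central series, and $F/\gamma_{c+1}(F)$ is torsion-free. The image of $w$ in this nilpotent group is central of infinite order, so Lemma~\ref{lem-central} applies. This proves (i) and (iii) for scalars.

\textbf{Commutators.} Let $u$ be nonscalar, take $k>500/\ell(u)$, and let $s$ be the permutation matrix of a $k$-cycle in a unital copy of $M_k(\mathbb{C})$. Theorem~\ref{thm-cyclic} gives $u\in C(s)C(s^{-1})$, and every element of this set is a commutator.

\textbf{Symmetries.} A cycle is a product of two permutations of order at most two, so the same factorisation proves (ii) for nonscalars. Scalars are covered by \cite{BNS}, and also by the following argument. Let the infinite dihedral group $\langle\sigma,\rho\mid\sigma^2=\rho^2=1\rangle$ act on $\Z^2=\langle a,z\rangle$ by fixing $z$ and setting $\sigma a\sigma=a^{-1}$ and $\rho a\rho=z^2a^{-1}$. In the solvable semidirect product,
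\[
z=(za^{-1}\rho)\cdot\rho\cdot(a\sigma)\cdot\sigma,
\]
and each factor has square $1$. Apply Lemma~\ref{lem-central}.

For sharpness we argue as in \cite{HalmosKakutani}. If $\lambda=s_1s_2s_3$ with symmetries $s_i$, then $\lambda s_3=s_1s_2$ is conjugate to its inverse. Comparing spectra gives $\lambda^4=1$.

\textbf{Words.} For nontrivial $w$, the set $w(\SU(2))$ is connected and conjugation-invariant, and it contains $1$. It is larger than $\{1\}$ because $\SU(2)$ contains free groups of every finite rank. Hence it contains $K(\pi/k)$ for all large $k$.

The $k$-dimensional irreducible representation sends an element of this class to a matrix with eigenvalues $e^{i\pi(k-1-2j)/k}$, for $0\le j<k$. That matrix is conjugate to a scalar multiple of a cyclic shift. Thus $w_1(G)$ and $w_2(G)$ both contain $k$-cyclic classes for all large $k$, and Theorem~\ref{thm-cyclic} covers the nonscalars.

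\textbf{One class.} Let the infinite dihedral group act on the $2$-adic integers by $x\mapsto x+1$ and $x\mapsto-x$. Embed the crossed product in $M$ by \ref{F3}, and let $s$ implement the translation. Then $s$ is conjugate to $s^{-1}$, and it is $2^j$-cyclic for every $j$. By Theorem~\ref{thm-cyclic}, the square of $C=C(s)$ contains every nonscalar, and it also contains $1$.

For the cube we use one-letter completion, as in \cite{Cooke}. Some projection $p$ of trace $1/2$ satisfies $sps^*=1-p$. By \ref{F1} and \ref{F2}, another member of $C$ commutes with $p$. These two members are not proportional, so for any $u\in G$ one of them, say $c$, makes $uc^{-1}$ nonscalar. Therefore $u\in C^3$.

Finally, suppose $C(a)^2=G$. Then $\lambda a^{-1}\in C(a)$ for all $\lambda\in\T$, and in particular $a^{-1}\in C(a)$. So there are unitaries $v_\lambda$ with $v_\lambda av_\lambda^*=\lambda a$. In $L^2(M,\tau)$ they are eigenvectors of the unitary operator $x\mapsto axa^*$ with distinct eigenvalues. They form an uncountable orthonormal family, so the predual of $M$ is not separable.
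\end{proof}

\section{Commutators of invertible elements}\label{sec-gl}

Throughout this section, commutators are taken in invertible groups. We first bound the commutator length by an absolute constant, and then use triangular decompositions to reduce it to one.

\subsection{A uniform bound}

The recursion of Proposition~\ref{prop-sixteen} needs an extra precaution here, since a direct sum of invertible elements need not be bounded. Following the method of \cite{FackHarpe}, we remove a part with finite spectrum at each step.

\begin{lemma}[Finite spectrum]\label{lem-finite}
Let $f$ be positive and invertible with finite spectrum, and suppose $\tau(\log f)=0$. Then $f$ is the commutator of a unitary and an element $e^g$, where $g=g^*$ and $\|g\|\le2\|\log f\|$.
\end{lemma}

\begin{proof}
By matching positive and negative eigenvalues, cut $1$ into finitely many projections commuting with $f$, on each of which $\log f$ is zero or takes two values $\alpha>0>-\beta$ with mean zero. It suffices to treat one corner of the second kind.

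On the circle $[0,\alpha+\beta)$, let $R$ be rotation by $\alpha$ and let $g(x)=x$. The function $g\circ R-g$ equals $\alpha$ on $[0,\beta)$ and $-\beta$ elsewhere, so it has the distribution of $\log f$. Embed the crossed product by $R$ in the corner, using \ref{F3}. By \ref{F1}, $f$ is unitarily conjugate to $e^{g\circ R}e^{-g}$, which is a commutator of the stated form.
\end{proof}

\begin{proposition}[Nine commutators]\label{prop-nine}
Every $x\in\GL(M)$ with $\Det x=1$ is a product of nine commutators.
\end{proposition}

\begin{proof}
Write $x=u|x|$ with $u$ unitary. Choose a partition $(r_j)_{j\ge1}$ with $\tau(r_j)=2^{-j}$ and with $r_1$ commuting with $|x|$. Identify the corners of $1-r_1$ and $r_1$, so that
\[
|x|=a\oplus b=(a\oplus a^{-1})(1\oplus ab).
\]
The factor $a\oplus a^{-1}$ is the commutator of $a\oplus1$ and the flip. Take the polar decomposition of $ab$, with positive part $h_1\in r_1Mr_1$. By Corollary~\ref{cor-lengths}(i), $x$ is a product of three commutators and $h_1+(1-r_1)$. Also $\tau(\log h_1)=0$, by \ref{F4}.

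Suppose we have a positive invertible $h_j\in r_jMr_j$ with $\tau(\log h_j)=0$. Choose a positive function $f_j$ of $h_j$ with finite spectrum, such that $\tau(\log f_j)=0$ and $\|\log h_j-\log f_j\|\le1/2$. Cut $r_j$ into two halves commuting with $h_j$, identify each with $r_{j+1}$, and write $f_j^{-1}h_j=a_j\oplus b_j$. Define $h_{j+1}$ by the polar decomposition $b_ja_j=w_jh_{j+1}$. Then $\tau(\log h_{j+1})=0$ and $\|\log h_{j+1}\|\le1$. In the corner of $r_j+r_{j+1}$ we have
\[
h_j\oplus h_{j+1}^{-1}=(f_j\oplus1)\,\bigl(a_j\oplus b_j\oplus(b_ja_j)^{-1}\bigr)\,(1\oplus1\oplus w_j).
\]
The outer factors are commutators by Lemma~\ref{lem-finite} and Corollary~\ref{cor-lengths}(i). The middle factor is the commutator of $a_j\oplus b_ja_j\oplus1$ and a cyclic shift. All the elements entering these commutators, and their inverses, are bounded independently of $j$.

Consequently the direct sum of the $h_j\oplus h_{j+1}^{-1}$ over odd $j$ is a product of three commutators. So is the direct sum over even $j$, extended by the identity on $r_1$. The product of these two elements is $h_1+(1-r_1)$.
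\end{proof}

\subsection{Prescribing the pivots}

\begin{definition}[Pivots]
Let $N$ be a $\II$ factor. An element $x\in\GL_k(N)$ \emph{admits the pivots} $d_1,\dots,d_k\in\GL(N)$ if it is similar to $L\diag(d_1,\dots,d_k)U$, where $L$ is lower and $U$ is upper unitriangular.
\end{definition}

\begin{lemma}[Merging commutators]\label{lem-merge}
If $x$ admits pivots that are all commutators in $\GL(N)$, then $x$ is a commutator.
\end{lemma}

\begin{proof}
Write $d_j=b_ja_jb_j^{-1}a_j^{-1}$, and rescale the $a_j$ so that their spectra are pairwise disjoint. Then $x$ is similar to $XY^{-1}$, where
\[
X=L\diag(b_ja_jb_j^{-1}),\qquad Y=U^{-1}\diag(a_j).
\]
If $a,a'\in N$ have disjoint spectra, the map $z\mapsto az-za'$ is invertible on $N$ \cite{Rosenblum}. Hence a triangular matrix whose diagonal entries have disjoint spectra is similar to its diagonal. So $X$ and $Y$ are both similar to $\diag(a_j)$, and $XY^{-1}$ is a commutator.
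\end{proof}

In particular, unitriangular matrices are commutators. Thus an element admitting the pivots $d_1,\dots,d_k$ has determinant $\prod_j(\Det d_j)^{1/k}$. For a cyclic matrix, we can prescribe the pivots subject to one condition on their product.

\begin{lemma}[Pivots of a cyclic matrix]\label{lem-telescope}
Let $x\in\GL_k(N)$, and suppose that $v,xv,\dots,x^{k-1}v$ is a basis of the right module $N^k$. Then there is $g\in\GL(N)$ such that $x$ admits the pivots $d_1,\dots,d_k$ whenever $d_1\cdots d_k=g$.
\end{lemma}

\begin{proof}
Let $W$ be the span of $xv,\dots,x^{k-1}v$. The quotient $N^k/W$ is free on the image of $v$, so we may define $g\in N$ by $x^kv\equiv(-1)^{k-1}vg\pmod W$.

Given invertible $d_1,\dots,d_{k-1}$, put $v_1=v$ and $v_{j+1}=xv_j-v_jd_j$. These vectors form a basis, and $xv_1,\dots,xv_{k-1}$ span $W$. In this basis the first $k-1$ columns of $x$ are lower bidiagonal, with diagonal entries $d_j$. Use them to clear the first $k-1$ entries of the last column. This shows that $x$ admits pivots $d_1,\dots,d_{k-1},d'$, where $d'$ is invertible and $xv_k\equiv v_kd'\pmod W$.

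Modulo $W$ we also have $v_{j+1}\equiv-v_jd_j$ and $xv_k\equiv x^kv$. These relations telescope to
\[
x^kv\equiv(-1)^{k-1}v\,d_1\cdots d_{k-1}d'.
\]
Hence $d_1\cdots d_{k-1}d'=g$, which proves both that $g$ is invertible and that $d'$ has the required value.
\end{proof}

A general nonscalar need not be cyclic. Elimination still reduces it to a cyclic $2\times2$ block.

\begin{lemma}[Pivots of a nonscalar]\label{lem-sourour}
Let $x\in\GL(M)$ be nonscalar. For all sufficiently large $k$ there are an identification $M=M_k(N)$ and an element $g\in\GL(N)$ such that $x$ admits the pivots $1,\dots,1,d,d^{-1}g$ for every $d\in\GL(N)$.
\end{lemma}

\begin{proof}
As $x$ is not central, some projection $e$ has $(1-e)xe\ne0$. This operator is bounded below on a nonzero projection $p_0\le e$. For large $k$, choose $p\le p_0$ of trace $1/k$. Then $(1-p)xp$ is bounded below on $p$, and its range projection $q$ has trace $1/k$ and is orthogonal to $p$. Taking $p$ and $q$ as the first two diagonal matrix units makes the entry $x_{21}$ invertible.

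We prove the conclusion by induction on $k\ge2$, for every $x\in\GL_k(N)$ with an invertible off-diagonal entry. After permuting coordinates, this entry is $x_{21}$. For $k=2$, apply Lemma~\ref{lem-telescope} with $v=e_1$. For $k\ge3$, use the basis $e_1,\ xe_1-e_1,\ e_3,\dots,e_k$ to write
\[
x=\begin{pmatrix}1&\rho\\c&y\end{pmatrix},\qquad c=(1,0,\dots,0)^{\mathsf T}.
\]
The Schur complement $x'=y-c\rho$ is invertible. If $\psi$ is a row with $\psi c=0$, conjugating $x$ by $\left(\begin{smallmatrix}1&\psi\\0&1\end{smallmatrix}\right)$ preserves the first column and replaces $x'$ by $(1-c\psi)x'$. We may therefore add any left combination of the other rows of $x'$ to its first row.

Let $(a_i)$ be the second column of $x'$, and choose $b_i\in N$ with $\sum_ib_ia_i=1$. Invertible elements are norm dense in $N$, by polar decomposition and \ref{F1}. Replace $b_1$ by a nearby invertible $b$. Then $a_1+\sum_{i>1}b^{-1}b_ia_i$ is invertible, so we can arrange that $x'_{12}$ is invertible. Finally, $x$ admits the pivot $1$ followed by any list of pivots admitted by $x'$. This completes the induction.
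\end{proof}

\subsection{The kernel of the determinant}

The cyclic case now reduces nine commutators to two, and the last two pivots reduce two to one.

\begin{theorem}[Invertible commutators]\label{thm-gl}
An invertible element $x$ of a $\II$ factor $M$ is a commutator in $\GL(M)$ if and only if $\Det x=1$.
\end{theorem}

\begin{proof}
Necessity is \ref{F4}. Suppose $\Det x=1$. A scalar of determinant one is unitary and is covered by Corollary~\ref{cor-lengths}(i), so assume that $x$ is nonscalar.

\textbf{Two commutators.} By Lemma~\ref{lem-sourour} with $k\ge9$, the element $x$ is similar to $LB$, where $L$ is lower unitriangular and $B$ is upper triangular with invertible diagonal entries. Let $L_0$ have ones on the diagonal and the subdiagonal, and zeros elsewhere. Then
\[
LB=(LL_0^{-1})(L_0B).
\]
The first factor is a commutator by Lemma~\ref{lem-merge}. The second has invertible subdiagonal entries and vanishes below them, so Lemma~\ref{lem-telescope} applies to it with $v=e_1$. The element $g$ supplied by that lemma has determinant one. By Proposition~\ref{prop-nine} in $N$, it is a product of $k$ commutators. Taking these as pivots, Lemma~\ref{lem-merge} shows that $L_0B$ is a commutator. Thus, in every $\II$ factor, each element of determinant one is a product of two commutators.

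\textbf{One commutator.} Apply Lemma~\ref{lem-sourour} to $x$ again. The resulting $g\in\GL(N)$ has determinant one, so $g=dd'$ for two commutators $d,d'$ in $\GL(N)$. Then $x$ admits the pivots $1,\dots,1,d,d'$, and it is a commutator by Lemma~\ref{lem-merge}.
\end{proof}

\end{document}
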